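\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\fH}{\mathfrak H}
\newcommand{\Om}{\Omega}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Ri}{\mathrm{Ri}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Linear inviscid damping for vortex columns]{Linear inviscid damping and Kelvin waves for three-dimensional vortex columns}
\author{Claude}
\date{Autonomous unpublished manuscript}

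\begin{abstract}
We prove linear inviscid damping for the 3-D Euler equations around a class of vortex columns containing the Lamb--Oseen and Kaufmann--Scully vortices. In each Fourier mode that is neither planar nor axisymmetric, a smooth perturbation with localized vorticity converges in the energy norm to a superposition of Kelvin waves. No spectral assumption is needed. We also compute the leading term of the part of the solution carried by the interior of the continuous spectrum. Its decay rate depends on the radius through the local Richardson number, and is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the incompressible Euler equations in $\R^3$,
\[
\pa_t\mathbf v+\mathbf v\cdot\nabla\mathbf v+\nabla p=0,\qquad \nabla\cdot\mathbf v=0.
\]
In cylindrical coordinates, a vortex column is a steady solution $\mathbf v=r\Om(r)e_\theta$. Its vorticity is $We_z$ with $W=2\Om+r\Om'$, and we write $\Phi=2\Om W$. A perturbation $u(t,r)e^{i(m\theta+kz)}$, with $u=(u_r,u_\theta,u_z)$, obeys the linearized equations
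\begin{equation}\label{eq:lin}
\pa_tu+im\Om u+Mu+\nabla p=0,\qquad \frac1r(ru_r)'+\frac{im}ru_\theta+iku_z=0,
\end{equation}
where $Mu=(-2\Om u_\theta,Wu_r,0)$ and $\nabla p=(p',imp/r,ikp)$.

We treat the case $mk\ne0$. By conjugation and reflection, we may assume $m\ge1$ and $k>0$. Let $\|\cdot\|$ be the norm of $L^2((0,\infty),r\,dr)$, let $X$ be the space of divergence-free fields with finite norm, and let $\mathbb P$ be the orthogonal projection onto $X$. Then
\[
u(t)=e^{-imt\cL}u_0,\qquad \cL=\mathbb P\Big(\Om-\frac imM\Big),
\]
and $\cL$ is bounded on $X$.

The study of \eqref{eq:lin} goes back to Kelvin \cite{Kel}, who found neutral oscillations of the column, now called Kelvin waves. Howard and Gupta \cite{HG} gave a sufficient condition for spectral stability in a given mode. Spectral stability in all modes was proved by Gallay and Smets \cite{GS1} for a large class of profiles. In \cite{GS2}, they showed that the energy grows at most subexponentially. See \cite{FSJ,RS} for numerical and formal studies of the spectrum, and \cite{AO} for instability in the presence of an axial flow.

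In two dimensions, the effect of the continuous spectrum is well understood. Mixing of the vorticity makes the velocity decay, which is called inviscid damping; see \cite{BM} for the nonlinear result near the Couette flow. For shear flows with critical points, Wei, Zhang and Zhao \cite{WZZ} proved the linear damping, and the vorticity depletion predicted in \cite{BoM}, by means of a limiting absorption principle. Optimal estimates are in \cite{BCJ}. Bedrossian, Coti Zelati and Vicol \cite{BCV} treated planar vortices, which is the case $k=0$ of \eqref{eq:lin}, and Dahne and Jia \cite{DJ} recently treated a dipole. For $m=0$, there is no mixing and the relevant mechanism is dispersion; see Miao, Ren and Zhang \cite{MRZ} for columns driven by the Coriolis force.

For $mk\neq0$, we know of no published result that determines the large time behaviour around a smooth vortex column. Even the boundedness of smooth solutions around the Lamb--Oseen vortex does not follow from \cite{GS1,GS2}. Two features separate this case from the planar one. The critical layer is a double pole of the eigenvalue equation, and infinitely many Kelvin waves accumulate at an endpoint of the continuous spectrum. Our aim is to settle this case.

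We make the following assumptions on the profile.
\begin{itemize}
\item[(A1)] $W(|x|)$ is smooth on $\R^2$, $W>0$, $W(0)=2$, and $W'(r)<0$ for $r>0$.
\item[(A2)] $J=\Phi/(\Om')^2$ satisfies $J'<0$ on $(0,\infty)$, and $rJ'\to0$ as $r\to\infty$.
\item[(A3)] $W$ extends holomorphically to some sector $\{|\zeta|>R_0,\ |\arg\zeta|<\vartheta_0\}$, where it satisfies $|W(\zeta)|\le C|\zeta|^{-4}$.
\end{itemize}
They hold for the Lamb--Oseen vortex $W=2e^{-r^2}$ and the Kaufmann--Scully vortex $W=2(1+r^2)^{-2}$; see \cite{GS1} for (A2). They imply that $\Om'<0$ for $r>0$ and that $\Om$ decreases from $1$ to $0$. They also imply the hypotheses of \cite{GS1,GS2}, from which we use the following fact \cite[Section 2]{GS2}:
\begin{equation}\label{eq:GS}
\begin{gathered}
\sigma(\cL)\subset\R,\ \text{ and }\ \sigma(\cL)\setminus[0,1]\ \text{ consists of}\\
\text{isolated eigenvalues of finite algebraic multiplicity.}
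\end{gathered}
\end{equation}

Let $\{c_n\}$ be the eigenvalues of $\cL$ in $\R\setminus(0,1]$. A \emph{Kelvin wave} is a solution $e^{-imc_nt}w$ with $\cL w=c_nw$. We call $u_0\in X$ \emph{admissible} if its vorticity is in $L^2(r\,dr)$, is smooth on $(0,\infty)$, and vanishes for large $r$. The vorticity need not vanish near the axis.

\begin{theorem}\label{thm:main}
Assume \textup{(A1)--(A3)}, and let $m\ge1$, $k>0$. For every admissible $u_0$, there are $u_n\in\ker(\cL-c_n)$ such that the series $\sum_ne^{-imc_nt}u_n$ converges in $X$, unconditionally and uniformly in $t$, and
\[
\lim_{t\to+\infty}\Big\|u(t)-\sum_ne^{-imc_nt}u_n\Big\|=0.
\]
In particular, $\sup_{t\ge0}\|u(t)\|<\infty$.
\end{theorem}

To describe the decay, we introduce the local Richardson number and an associated exponent,
\[
\Ri(r)=\frac{k^2}{m^2}J(r),\qquad d(r)=\frac12-\Re\sqrt{\frac14-\Ri(r)}\in\Big(0,\frac12\Big],
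\]
and the matrices
\[
A(r)=\frac1{r\Om'}\begin{pmatrix}W&m^2+k^2r^2\\-\Phi/m^2&-2\Om\end{pmatrix},\qquad
\Lambda(r)=-i\begin{pmatrix}W/(mr)&m/r\\0&k\end{pmatrix}.
\]
Since $\operatorname{tr}A=1$ and $\det A=\Ri$, the eigenvalues of $A$ have real parts $d$ and $1-d$. Set $\check\chi(\tau)=\frac1{2\pi}\int\chi(b)e^{-ib\tau}db$. The part of the solution with angular phase velocity in the support of $\chi$ is
\begin{equation}\label{eq:filter}
u_\chi(t)=m\int_0^\infty\check\chi\big(m(t-s)\big)u(s)\,ds.
\end{equation}

\begin{theorem}\label{thm:rate}
Under the assumptions of Theorem \ref{thm:main}, there is a continuous function $\xi:(0,\infty)\to\C^2$, linear in $u_0$, with the following property. For every $\chi\in C_c^\infty(0,1)$ and compact $K\subset(0,\infty)$, there is $\delta>0$ such that, uniformly for $r\in K$ and $\tau=mt\ge1$,
\begin{align*}
\begin{pmatrix}u_{\chi,\theta}\\u_{\chi,z}\end{pmatrix}&=\chi(\Om)e^{-i\Om\tau}\Lambda\,\tau^{-A}\xi+O\big(\tau^{-d(r)-\delta}\big),\\
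u_{\chi,r}&=-\frac i{r\tau}\chi(\Om)e^{-i\Om\tau}\big(A\,\tau^{-A}\xi\big)_1+O\big(\tau^{-1-d(r)-\delta}\big).
\end{align*}
Moreover, for each $r>0$, the map $u_0\mapsto\xi(r)$ is onto $\C^2$.
\end{theorem}

We add several comments on these theorems.

\begin{itemize}
\item[1.] The tangential part of $u_\chi$ decays like $t^{-d(r)}$ and the radial part like $t^{-1-d(r)}$, with an extra factor $\log t$ at a radius where $\Ri=\frac14$. These rates are attained, because $\xi(r)$ is arbitrary. All three components are damped, whereas for $k=0$ the component $u_z$ is merely transported.

\item[2.] For the Lamb--Oseen vortex, $d(r)\to0$ as $r\to\infty$. When $\chi\in C_c^\infty(0,1)$, the filter \eqref{eq:filter} removes the Kelvin series up to a rapidly decaying term. Hence no algebraic rate can hold in Theorem \ref{thm:main} for all admissible data.

\item[3.] The same exponents are known for stratified shear flows; see \cite{BS,YL,CN} for constant and \cite{EN} for variable Richardson number. For swirling flows, algebraic behaviour due to the continuous spectrum was derived formally in \cite{HP}.

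\item[4.] Our results are for fixed $(m,k)$, and we do not track the dependence of the constants on these numbers. The contributions of the two endpoints of $[0,1]$ are controlled without a rate.
\end{itemize}

\section{Sketch and key ideas of the proof}

From now on, we use the time variable $\tau=mt$. Constants may depend on $W,m,k$ and $u_0$. For $c=b+i\ve$ with $\ve>0$, put
\[
U(c)=(c-\cL)^{-1}u_0,\qquad g=c-\Om(r).
\]
By \eqref{eq:GS}, we have for $\tau>0$
\begin{equation}\label{eq:laplace}
e^{-\ve\tau}u(\tau)=\frac i{2\pi}\int_\R e^{-ib\tau}U(b+i\ve)\,db .
\end{equation}
For $\chi\in C_c^\infty(\R)$, we define
\begin{equation}\label{eq:uchi}
u_\chi(\tau)=\lim_{\ve\to0+}\frac i{2\pi}\int\chi(b)e^{-ib\tau}U(b+i\ve)\,db,
\end{equation}
where the limit is taken in $L^2((0,R),r\,dr)$ for every $R$. Once $u$ is known to be bounded, this agrees with \eqref{eq:filter}. The main task is to show that the limit exists and that
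\begin{equation}\label{eq:goal}
\lim_{\tau\to+\infty}\Big\|u_\chi(\tau)-\sum_n\chi(c_n)e^{-ic_n\tau}u_n\Big\|=0 .
\end{equation}
This statement is additive in $\chi$, so it can be proved locally in $b$.

Our starting point is the method of Wei, Zhang and Zhao \cite{WZZ}. They reduce the limiting absorption principle to the absence of nontrivial solutions of a limit problem, and at a stagnation point they do so by compactness. They then turn integrable bounds on the boundary values of the resolvent into decay by the Riemann--Lebesgue lemma. We carry out this plan in three regions.

For $0<b<1$, there is a critical layer. Since $W>0$, the data can be written through a displacement field, which makes the source vanish there. The resolvent is then $O(|b-\Om(r)|^{\delta-1})$, which is integrable in $b$. The limit problem has no solution because $J$ is monotone. This is done in Sections \ref{sec:HG}--\ref{sec:LAP}.

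The value $b=1$ corresponds to the axis. No uniform resolvent bound can hold near it, because the poles $c_n$ accumulate there. We therefore use the compactness argument to prove a \emph{sign} instead of a bound. After division by $g^{1/2}$, the resolvent is locally that of a self-adjoint operator, and the spectral theorem controls the Kelvin waves and the continuous spectrum together. This is Section \ref{sec:axis}.

As $b\to0+$, the critical layer moves to infinity and $d$ may tend to zero. The loss $1/d$ is compensated by a factor $W$ in the formula for the velocity. In Section \ref{sec:far}, we combine this with the exponential decay of the solution in $r$.

\section{The Howard--Gupta equation}\label{sec:HG}

We write $\ka=(k^2+m^2/r^2)^{1/2}$ and $\rho=1/(r\ka^2)$. For a vector $w$, we set
\[
w_\parallel=\frac1\ka\Big(\frac mrw_\theta+kw_z\Big),\qquad w_\perp=\frac1\ka\Big(kw_\theta-\frac mrw_z\Big).
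\]

\subsection{Reduction of the data}
Let $\omega$ be the vorticity of $u_0$, so that $\omega_r=\frac{im}ru_{0,z}-iku_{0,\theta}$ and $\omega_\theta=iku_{0,r}-u_{0,z}'$. Define
\[
h=-\frac mk\Big(\frac{\omega_r}W,\ \frac{\omega_\theta}{2\Om},\ \frac{\omega_z}W+\frac{W'\omega_r}{ikW^2}-\frac{m\Om'\omega_\theta}{k\Phi}\Big).
\]
Then $h$ is in $L^2(r\,dr)$, is smooth on $(0,\infty)$, and vanishes for large $r$. It is divergence free, because $\omega$ is and $\frac1r(\frac1{2\Om}-\frac1W)=\Om'/\Phi$. Substitution gives
\[
u_0=-\frac imMh+\nabla\frac{u_{0,z}}{ik}.
\]
Therefore $V(c)=U(c)+h\in X$ solves, for some pressure $P$,
\begin{equation}\label{eq:V}
gV+\frac imMV+\nabla P=gh .
\end{equation}
A term of $U$ that is independent of $c$ contributes a multiple of $\check\chi(\tau)$ to \eqref{eq:uchi}. So we may replace $U$ by $V$ there, up to an error $O(\tau^{-\infty})$.

\subsection{Two forms of the equation}
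Put $\psi=rV_r$ and $Y=(\psi,P)^T$. The last two components of \eqref{eq:V} give
\begin{equation}\label{eq:tang}
(V_\theta,V_z)^T=(h_\theta,h_z)^T+g^{-1}\Lambda Y .
\end{equation}
The divergence condition and the first component then give
\begin{equation}\label{eq:sys}
Y'=\frac{g'}gAY-\frac gr\begin{pmatrix}0\\\psi\end{pmatrix}+\begin{pmatrix}-ir\ka h_\parallel\\gh_r+2i\Om h_\theta/m\end{pmatrix}.
\end{equation}
In terms of $\psi$ alone, the velocity is
\begin{equation}\label{eq:vel}
V_r=\frac\psi r,\qquad V_\parallel=\frac{i\psi'}{r\ka},\qquad V_\perp=h_\perp-\frac{ikW}{mr}\,\frac\psi{\ka g}.
\end{equation}
For $\sigma\in[0,1]$, let
\[
q_\sigma=-r\Big(\frac{(1-\sigma)W+2\sigma\Om}{m^2+k^2r^2}\Big)'\ge0,\qquad
N_\sigma=\frac{(\Om')^2}{\ka^2}\big(\Ri-\sigma(1-\sigma)\big).
\]
These functions are bounded, and they tend to zero as $r\to0$ and as $r\to\infty$. Eliminating $P$ from \eqref{eq:sys} yields the Howard--Gupta equation
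\begin{equation}\label{eq:HG}
-(\rho\psi')'+\mathcal U_c\psi=h_1-\Big(\frac{h_2}\ka\Big)'+\frac{h_3}{\ka g},\qquad
\mathcal U_c=\frac1r\Big(1+\frac{q_0}g-\frac{N_0}{g^2}\Big),
\end{equation}
where $h_1=h_r$, $h_2=-ih_\parallel$ and $h_3=i(2k\Om h_\perp/m-\Om'h_\parallel)$.

Following Howard \cite{How}, we substitute $\psi=g^\sigma y$, using the principal branch. Since $\rho g'=(2\Om-W)/(m^2+k^2r^2)$, the left side of \eqref{eq:HG} multiplied by $g^\sigma$ is
\begin{equation}\label{eq:Hs}
-(\rho g^{2\sigma}y')'+\frac1r\big(g^{2\sigma}+q_\sigma g^{2\sigma-1}-N_\sigma g^{2\sigma-2}\big)y .
\end{equation}
Let $\cV$ be the Hilbert space with squared norm $\int_0^\infty(\rho|y'|^2+|y|^2/r)\,dr$. Cutting off near $0$ and $\infty$ shows that $C_c^\infty(0,\infty)$ is dense in $\cV$. Let $\mathfrak a_c^\sigma$ be the sesquilinear form on $\cV$ associated with \eqref{eq:Hs}. For $c\notin[0,1]$, we obtain
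\begin{equation}\label{eq:weak}
\mathfrak a_c^\sigma(y,\phi)=\int_0^\infty g^\sigma\Big(h_1\bar\phi+\frac{h_2}\ka\bar\phi'+\frac{h_3+\sigma g'h_2}{\ka g}\bar\phi\Big)dr\qquad(\phi\in\cV).
\end{equation}

\subsection{Solutions of finite energy near $0$ and $\infty$}

\begin{lemma}\label{lem:ends}
Let $I=(0,r_1]$ or $I=[r_2,\infty)$, and let $b_0\in\R\setminus\overline{\Om(I)}$. For $c$ in a complex neighbourhood of $b_0$, the solutions of \eqref{eq:sys} on $I$ with $V\in L^2(I,r\,dr)$ form an affine line $Y^*+\C Y^0$. Here $Y^0\not\equiv0$ solves the homogeneous system and is real for real $c$. Both $Y^*$ and $Y^0$ are holomorphic in $c$, locally uniformly in $r$, and their velocities are holomorphic with values in $L^2(I,r\,dr)$.
\end{lemma}

\begin{proof}
Since $g$ is bounded away from zero, finite energy means that $\psi$ has finite $\cV$-norm on $I$. On a smaller interval $(0,r_-]$ or $[r_+,\infty)$, we have $|r\,\mathcal U_c-1|\le\frac12$. By the Lax--Milgram theorem, \eqref{eq:HG} has there a unique solution of finite energy for each value of $\psi(r_\pm)$. This solution is holomorphic in $c$, and it is real if $c$ and the data are real. We extend it to $I$ by the differential equation.
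\end{proof}

\section{Spectral analysis of the linearized operator}

\subsection{Kelvin waves}

\begin{lemma}\label{lem:kelvin}
The poles of $U$ in $\C\setminus[0,1]$ are simple. If $u_n$ denotes the residue at $c_n$, then $\cL u_n=c_nu_n$, and \eqref{eq:goal} holds for $\chi\in C_c^\infty(\R\setminus[0,1])$.
\end{lemma}

\begin{proof}
Take $\sigma=0$ if $c_n<0$, and $\sigma=1$ if $c_n>1$. The form $\mathfrak a=\mathfrak a^\sigma_{c_n}$ is Hermitian. Its derivative $\dot{\mathfrak a}$ with respect to $c$ is definite, because in the two cases $\dot{\mathfrak a}(y,y)$ equals
\[
\int\Big(-\frac{q_0}{g^2}+\frac{2N_0}{g^3}\Big)|y|^2\frac{dr}r<0,\qquad
\int\Big(2g\rho|y'|^2+(2g+q_1)\frac{|y|^2}r\Big)dr>0 .
\]
Suppose that $y=(c-c_n)^{-p}(y_0+(c-c_n)y_1+\cdots)$ with $p\ge2$ and $y_0\ne0$. Then \eqref{eq:weak} gives $\mathfrak a(y_0,\cdot)=0$ and $\mathfrak a(y_1,y_0)+\dot{\mathfrak a}(y_0,y_0)=0$. By symmetry $\mathfrak a(y_1,y_0)=0$, which is a contradiction. So the pole is simple, by \eqref{eq:vel}.

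Multiplying $(c-\cL)U=u_0$ by $c-c_n$ shows that $\cL u_n=c_nu_n$. Finally, the contribution of $(c-c_n)^{-1}$ to \eqref{eq:uchi} is
\begin{equation}\label{eq:pole}
\int_0^\infty\check\chi(\tau-s)e^{-ic_ns}ds=\chi(c_n)e^{-ic_n\tau}+O(\tau^{-\infty}),
\end{equation}
and a holomorphic remainder contributes $O(\tau^{-\infty})$.
\end{proof}

\subsection{Solutions near the critical layer}
For $b\in(0,1)$, let $r_b=\Om^{-1}(b)$ and $A_b=A(r_b)$. We use the variable $x=b-\Om(r)$, so that $g=x+i\ve$. When $\ve=0$, powers of $g$ mean powers of $x+i0$. In the next lemma, $\pa_b$ is taken at fixed $x$ and $Z_0$.

\begin{lemma}\label{lem:local}
Let $b_0\in(0,1)$. There are $\delta,x_0>0$ such that the following holds for $b$ near $b_0$ and $0\le\ve\le1$. For each $Z_0\in\C^2$, the system \eqref{eq:sys} has a unique solution on $0<|x|\le x_0$ of the form
\begin{equation}\label{eq:trans}
Y=g^{A_b}Z,\qquad Z\ \text{continuous at }x=0,\qquad Z|_{x=0}=Z_0 .
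\end{equation}
The function $Z$ is affine in $Z_0$, and all $\pa_b^lZ$ are continuous in $(x,b,\ve)$. For $\ve=0$ and all $j,l\ge0$,
\begin{equation}\label{eq:Z}
\big|(x\pa_x)^j\pa_b^l(Z-Z_0)\big|\le C_{j,l}(1+|Z_0|)|x|^\delta .
\end{equation}
The same holds for the homogeneous system, with $Z$ linear in $Z_0$.
\end{lemma}

\begin{proof}
We have $A(r)-A_b=xA_1(x,b)$ with $A_1$ smooth. Hence \eqref{eq:sys} takes the form
\[
\pa_xY=g^{-1}A_bY+\mathcal EY+F,
\]
where $\mathcal E$, $F$ and their $b$-derivatives are bounded uniformly in $\ve$. They are smooth in $(x,b)$ when $\ve=0$. Put $\nu^2=\frac14-\Ri(r_b)$. Then $(A_b-\frac12)^2=\nu^2$, and so
\begin{equation}\label{eq:power}
g^{\pm A_b}=g^{\pm1/2}\Big(\cosh(\nu\log g)\pm\frac{\sinh(\nu\log g)}\nu\big(A_b-\tfrac12\big)\Big).
\end{equation}
With $d=d(r_b)$, it follows that $\pa_b^lg^{A_b}=O(|g|^d)$ and $\pa_b^lg^{-A_b}=O(|g|^{d-1})$, up to powers of $\log|g|$. The equation for $Z$ is
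\[
\pa_xZ=g^{-A_b}\mathcal Eg^{A_b}Z+g^{-A_b}F .
\]
Fix $0<\delta<d(r_{b_0})$. The coefficients of this equation and all their $b$-derivatives are $O(|x|^{\delta-1})$, and they are continuous in $(b,\ve)$ for $x\neq0$. For $\ve=0$, the same bound holds after applying $(x\pa_x)^j$. Since $|x|^{\delta-1}$ is integrable, the lemma follows by Picard iteration and dominated convergence.
\end{proof}

\subsection{Absence of embedded modes}
As in \cite{WZZ}, the relevant solutions are those that cross the critical layer in the way selected by $\ve\to0+$.

\begin{definition}
An embedded mode at $b\in(0,1)$ is a nonzero solution of \eqref{eq:sys} on $(0,\infty)\setminus\{r_b\}$, with $c=b$ and $h=0$, which has finite energy near $0$ and $\infty$ and has the form \eqref{eq:trans} near $r_b$.
\end{definition}

The first step of the following proof is the argument of Miles \cite{Mil} in matrix form. The second uses (A2) in the spirit of the critical layer analysis in \cite{GS1}.

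\begin{proposition}\label{prop:embed}
There is no embedded mode.
\end{proposition}

\begin{proof}
Let $Y$ be one. Then $Z_0\ne0$ by uniqueness. By Lemma \ref{lem:ends}, $Y$ is a constant multiple of a real solution on each side of $r_b$. Letting $x\to0+$ in $x^{-A_b}Y$, we may assume that $Z_0$ is real. Letting $x\to0-$ in $|x|^{-A_b}Y$, we find that
\[
e^{i\pi A_b}Z_0=i\cos(\pi\nu)Z_0-\frac{\sin(\pi\nu)}\nu\big(A_b-\tfrac12\big)Z_0
\]
is a complex multiple of a real vector. As $\nu^2<\frac14$, both $\cos(\pi\nu)$ and $\sin(\pi\nu)/\nu$ are real and nonzero. Thus $Z_0$ is a real eigenvector of the real matrix $A_b$. In particular $\Ri(r_b)\le\frac14$, and the eigenvalue is $\sigma$ or $1-\sigma$, where $\sigma=d(r_b)$.

Now work on $(r_b,\infty)$, where $g=x>0$, and put $y=g^{-\sigma}\psi$. By the first row of \eqref{eq:sys},
\[
\rho g^{2\sigma}y'\bar y=\rho g'x^{-1}\big((A(r)-\sigma)Y\big)_1\overline{Y_1}.
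\]
We claim that this tends to zero as $x\to0+$. Note that $(A_b-\sigma)x^{A_b}=x^{1-\sigma}(A_b-\sigma)$ and $A(r)-A_b=O(x)$. We use \eqref{eq:Z}, decreasing $\delta$ to absorb logarithms.
\begin{itemize}
\item If $A_bZ_0=\sigma Z_0$, then $(A(r)-\sigma)Y=O(x^{1-\sigma+\delta})$ and $Y=O(x^\sigma)$.
\item If $A_bZ_0=(1-\sigma)Z_0$ and $\sigma<\frac12$, then $(A(r)-\sigma)Y=O(x^{1-\sigma})$ and $Y=O(x^{\sigma+\delta})$.
\end{itemize}
The claim follows in both cases. Multiplying \eqref{eq:Hs} by $\bar y$ and integrating, we get
\[
\int_{r_b}^\infty\Big(\rho g^{2\sigma}|y'|^2+\big(g^{2\sigma}+q_\sigma g^{2\sigma-1}-N_\sigma g^{2\sigma-2}\big)\frac{|y|^2}r\Big)dr=0 .
\]
Here $q_\sigma\ge0$, and $N_\sigma=\ka^{-2}(\Om')^2(\Ri(r)-\Ri(r_b))\le0$ by (A2). Hence $y=0$ on $(r_b,\infty)$. This gives $Z_0=0$, a contradiction.
\end{proof}

\section{The limiting absorption principle}\label{sec:LAP}

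\begin{proposition}\label{prop:LAP}
Let $b_0\in(0,1)$. There are $r_1<r_{b_0}<r_2$ such that, for $b$ near $b_0$, the limit $V(b+i0,r)$ exists for $r\ne r_b$ and has the following properties.
\begin{itemize}
\item[1.] Outside $[r_1,r_2]$, the convergence holds in $L^2(r\,dr)$, uniformly in $b$. The limit is smooth in $b$, locally uniformly in $r$.
\item[2.] On $[r_1,r_2]$, $Y$ is given by \eqref{eq:trans} with $Z_0=Z_0(b,\ve)$ continuous for small $\ve\ge0$, and $Z_0(b,0)$ is smooth. In particular, for some $\delta>0$,
\[
|V(b+i\ve,r)|\le C|b-\Om(r)|^{\delta-1}.
\]
\item[3.] The limit is the only solution of \eqref{eq:sys} with $c=b$ that has finite energy near $0$ and $\infty$ and has the form \eqref{eq:trans}.
\end{itemize}
Consequently, $\|u_\chi(\tau)\|\to0$ as $\tau\to+\infty$ for every $\chi\in C_c^\infty(0,1)$.
\end{proposition}

\begin{proof}
Choose $r_1,r_2$ so close to $r_{b_0}$ that Lemma \ref{lem:local} applies on $[r_1,r_2]$. Use Lemma \ref{lem:ends} on the two remaining intervals. Matching $Y$ at $r_1$ and $r_2$ gives four linear equations for $Z_0$ and the two parameters on the affine lines. The coefficients are smooth in $b$ and continuous in $\ve\ge0$.

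At $(b,\ve)=(b_0,0)$, a nonzero solution of the homogeneous equations would be an embedded mode. By Proposition \ref{prop:embed}, the equations are therefore uniquely solvable near $(b_0,0)$. For $\ve>0$, their solution represents $V(b+i\ve)$. This proves 1--3, the bound being a consequence of \eqref{eq:tang} and \eqref{eq:power}.

Let $\chi$ be supported near $b_0$. By dominated convergence, the limit \eqref{eq:uchi} exists and equals the integral with $\ve=0$. Outside $[r_1,r_2]$, this integral tends to zero in $L^2$ by the Riemann--Lebesgue lemma for Bochner integrals. On $[r_1,r_2]$, it is uniformly bounded and tends to zero for each $r$. A partition of unity gives the result for general $\chi$.
\end{proof}

\section{The resolvent near $c=1$}\label{sec:axis}

\subsection{A symmetric formulation}
In this section, we take $\sigma=\frac12$ and write $q=q_{1/2}$, $N=N_{1/2}$. We have $\ka^2N\to4k^2/m^2$ as $r\to0$. So we can fix $r_0$ such that $n=\sqrt N$ is comparable to $1/\ka$ on $(0,r_0)$. Let
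\[
\fH=\cV\times L^2\big((0,r_0),dr/r\big),\qquad h_4=h_3+\tfrac12g'h_2,\qquad h_5=\frac{rh_4}{\ka n}.
\]
For $\ve>0$, put $y=g^{-1/2}\psi$, and define $w$ on $(0,r_0)$ by
\begin{equation}\label{eq:w}
gw-ny=g^{1/2}h_5 .
\end{equation}
Then \eqref{eq:weak} and \eqref{eq:w} become one equation $\cT(c)(y,w)=\mathcal F(c)$ in $\fH$, where
\begin{align*}
\langle\cT(c)(y,w),(\phi,\varphi)\rangle={}&\int_0^\infty\Big(\rho gy'\bar\phi'+(g+q)\frac{y\bar\phi}r\Big)dr-\int_{r_0}^\infty\frac Ng\,y\bar\phi\,\frac{dr}r\\
&+\int_0^{r_0}\big(gw\bar\varphi-nw\bar\phi-ny\bar\varphi\big)\frac{dr}r,\\
\langle\mathcal F(c),(\phi,\varphi)\rangle={}&\int_0^\infty g^{1/2}\Big(h_1\bar\phi+\frac{h_2}\ka\bar\phi'\Big)dr+\int_{r_0}^\infty g^{-1/2}\frac{h_4}\ka\bar\phi\,dr\\
&+\int_0^{r_0}g^{1/2}h_5\bar\varphi\,\frac{dr}r .
\end{align*}
Since $g=c-\Om$, we have
\begin{equation}\label{eq:T}
\cT(c)=c-\mathcal A-\cK(c).
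\end{equation}
Here $\mathcal A$ is bounded and self-adjoint, and $\cK(c)$ comes from the integral containing $N/g$. The operator $\cK(c)$ is holomorphic near $c=1$ and self-adjoint for real $c$. It is compact, by Rellich's theorem and because $N\to0$ at infinity.

To recover the velocity from \eqref{eq:vel}, we use $\psi'=g^{1/2}y'+\frac12g'\psi/g$ and
\[
\frac\psi{\ka g}=\frac{g^{1/2}w-h_5}{\ka n}\quad(r<r_0),\qquad \frac\psi{\ka g}=\frac{g^{-1/2}y}\ka\quad(r>r_0).
\]
Thus there are $V^1\in L^2(r\,dr)$ and bounded operators $\mathcal B_1,\mathcal B_2:\fH\to L^2(r\,dr)$, all independent of $c$, such that
\begin{equation}\label{eq:factor}
V(c)=V^1+\mathcal M(c)(y,w),\qquad \mathcal M(c)=g^{1/2}\mathcal B_1+\mathbf 1_{r>r_0}g^{-1/2}\mathcal B_2 .
\end{equation}

\subsection{The limit problem}

\begin{lemma}\label{lem:inj}
The operator $\cT(1)$ is injective.
\end{lemma}

\begin{proof}
Let $\cT(1)(y,w)=0$. Then $w=ny/g$, where $0<g=1-\Om\le Cr^2$, and the expression \eqref{eq:Hs} vanishes. With $\varpi=\rho gy'$, this reads
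\[
y'=\frac\varpi{\rho g},\qquad\varpi'=-\frac{\Theta y}{\rho g},\qquad\Theta=\frac{N-qg-g^2}{m^2+k^2r^2}=\frac{4k^2}{m^6}r^2+O(r^4).
\]
The function $\Theta$ is smooth, so $\Theta>0$ and $\Theta'>0$ on some interval $(0,r_*]\subset(0,r_0)$. On this interval,
\[
\Big(|y|^2+\frac{|\varpi|^2}\Theta\Big)'=-\frac{\Theta'}{\Theta^2}|\varpi|^2\le0 .
\]
If $y\not\equiv0$, it follows that $|\varpi|^2+r^2|y|^2\gtrsim r^2$ on $(0,r_*]$. But then
\[
\|(y,w)\|_\fH^2\ge\int_0^{r_*}\frac{|\varpi|^2+\rho N|y|^2/r}{\rho g^2}\,dr\gtrsim\int_0^{r_*}\frac{dr}{r^3}=\infty .
\]
Hence $y=0$ and $w=0$.
\end{proof}

\subsection{Positivity by compactness}
The next lemma is of the kind known for spectral points of positive type; see Langer, Markus and Matsaev \cite{LMM}.

\begin{lemma}\label{lem:herglotz}
There are a Hilbert space $\mathfrak G$, a bounded self-adjoint operator $S$ on $\mathfrak G$ with $\ker(S-1)=0$, and a bounded map $\cI:\fH\to\mathfrak G$ with the following property. For $c$ near $1$ with $\Im c>0$, the operator $\cT(c)$ is invertible, and
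\[
\cT(c)^{-1}-\cI^*(c-S)^{-1}\cI
\]
extends holomorphically to a neighbourhood of $1$.
\end{lemma}

\begin{proof}
We first claim that
\[
|\langle\cK'(1)v,v\rangle|\le\tfrac14\|v\|_\fH^2+C\|\cT(1)v\|_\fH^2\qquad(v\in\fH).
\]
Otherwise, there are unit vectors $v_j$ with $\cT(1)v_j\to0$ and $|\langle\cK'(1)v_j,v_j\rangle|\ge\frac14$. By Lemma \ref{lem:inj}, $v_j\rightharpoonup0$. As $\cK'(1)$ is compact, this is impossible.

By \eqref{eq:T}, $\Im\cT(c)=\ve\big(1-\cK'(1)+O(|c-1|)\big)$. Hence, on a small upper half-disc centred at $1$,
\begin{equation}\label{eq:pos}
\Im\langle\cT(c)v,v\rangle\ge\ve\Big(\tfrac12\|v\|_\fH^2-C_1\|\cT(c)v\|_\fH^2\Big).
\end{equation}
Thus $\cT(c)$ is injective. It is a compact perturbation of the invertible operator $c-\mathcal A$, so it is invertible. Moreover, \eqref{eq:pos} gives $\|\cT(c)^{-1}\|\lesssim1/\ve$, and shows that $H(c)=C_1c-\cT(c)^{-1}$ has nonnegative imaginary part.

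We now use the Riesz--Herglotz theorem in the half-disc. For each $v$, the measures $\pi^{-1}\Im\langle H(b+i\ve)v,v\rangle\,db$ converge weakly on the open diameter. The limit has mass at most $C\|v\|_\fH^2$ on a fixed smaller closed interval $I$ around $1$. By polarization, these limits define a positive operator-valued measure $E$ on $I$. The imaginary part of $H(c)-\int_I(\lambda-c)^{-1}dE(\lambda)$ has zero boundary values in the interior of $I$. So this function extends across it by reflection.

By Naimark's dilation theorem \cite{AG}, a positive operator-valued measure on $I$ has the form $E(\cdot)=\cI^*\mathbf 1_{(\cdot)}(S)\cI$, with $S$ self-adjoint and $\cI$ bounded. This gives the representation.

Finally, $i\ve\cT(1+i\ve)^{-1}v\to E(\{1\})v$ as $\ve\to0+$. Applying $\cT(1+i\ve)$ gives $\cT(1)E(\{1\})v=0$. So $E(\{1\})=0$ by Lemma \ref{lem:inj}. The range of $\cI$ is therefore orthogonal to $\ker(S-1)$, and we remove this kernel from $\mathfrak G$.
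\end{proof}

\begin{proposition}\label{prop:axis}
There are $\eta>0$, a vector $v_0\in\mathfrak G$ and a bounded operator $\mathcal Z:\mathfrak G\to L^2(r\,dr)$ such that, for every $\chi\in C_c^\infty(1-\eta,1+\eta)$,
\[
\lim_{\tau\to+\infty}\big\|u_\chi(\tau)-\mathcal Z\chi(S)e^{-i\tau S}v_0\big\|=0 .
\]
\end{proposition}

\begin{proof}
Take $\eta$ small, and fix $\chi_0\in C_c^\infty(1-2\eta,1+2\eta)$ equal to $1$ on $(1-\eta,1+\eta)$. Let $K_1^\ve$ and $K_2^\ve$ be the inverse Fourier transforms in $b$ of $\chi_0(b)\mathcal M(b+i\ve)$ and $\chi_0(b)\mathcal F(b+i\ve)$.

By Lemma \ref{lem:fourier}, the inverse transform of $\chi_0(b)(b+i\ve-\Om(r))^{1/2}$ is $O((1+|\tau|)^{-3/2})$, uniformly in $r$ and in $0\le\ve\le1$. The factor $\mathbf 1_{r>r_0}g^{-1/2}$ is smooth in $b$ on the support of $\chi_0$, uniformly in $r$. Hence $K_j^\ve\to K_j^0$ in $L^1(\R)$, with values in the bounded operators for $j=1$ and in $\fH$ for $j=2$.

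On the support of $\chi$, we have $V=V^1+(\chi_0\mathcal M)\cT^{-1}(\chi_0\mathcal F)$ by \eqref{eq:factor}. So Lemma \ref{lem:herglotz} shows that the limit \eqref{eq:uchi} exists and that
\[
u_\chi=K_1^0*\mathcal S*K_2^0+O(\tau^{-\infty}),
\]
where
\[
\mathcal S(\tau)=\int_0^\infty\check\chi(\tau-s)\,\cI^*e^{-isS}\cI\,ds+O\big((1+|\tau|)^{-\infty}\big).
\]
The function $\mathcal S$ is bounded on $\R$. As in \eqref{eq:pole}, $\mathcal S(\tau)-\cI^*\chi(S)e^{-i\tau S}\cI\to0$ in norm as $\tau\to+\infty$. Dominated convergence gives the result with
\[
\mathcal Z=\int K_1^0(s)\cI^*e^{isS}ds,\qquad v_0=\int e^{isS}\cI K_2^0(s)\,ds .\qedhere
\]
\end{proof}

\section{The resolvent near $c=0$}\label{sec:far}

\subsection{The solution decaying at infinity}
Let $\gamma=\int_0^\infty Wr\,dr$. By (A3) and Cauchy's inequalities, we can choose $\vartheta\in(0,\pi/8)$ and $R$ large such that, in $\Sigma=\{r+se^{i\vartheta}:r\ge R,\ s\ge0\}$,
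\begin{equation}\label{eq:asym}
\begin{gathered}
\Om=\gamma\zeta^{-2}+O(|\zeta|^{-4}),\qquad\Om'=-2\gamma\zeta^{-3}+O(|\zeta|^{-5}),\\
|q_0|+|N_0|\lesssim|\zeta|^{-6},\qquad|\Ri|+|\Ri'|\lesssim1 .
\end{gathered}
\end{equation}
We also require $h=0$ for $r\ge R-1$. For $\phi=\rho^{1/2}\psi$, equation \eqref{eq:HG} becomes
\begin{equation}\label{eq:jost}
\phi''=(k^2+Q_c)\phi,\qquad Q_c=\frac{m^2}{\zeta^2}+\frac{(\rho^{1/2})''}{\rho^{1/2}}+\ka^2\Big(\frac{q_0}g-\frac{N_0}{g^2}\Big).
\end{equation}

\begin{lemma}\label{lem:jost}
For $\Im c\ge0$, equation \eqref{eq:jost} has a solution $e^{-k\zeta}j(\zeta,c)$ on $\Sigma\setminus\{g=0\}$, continuous in $c$, with the following properties. Let $r\ge R$, $\ell=r^3|g(r)|$ and $\zeta=r+se^{i\vartheta}$ with $s\ge0$.
\begin{itemize}
\item[1.] If $\ell\gtrsim1$, then $|j-1|+|j'|\lesssim r^{-1}+\ell^{-1}$.
\item[2.] There is $\eta_1>0$ such that, if $|c|\le\eta_1r^{-2}$, then $\ell\gtrsim r$ and
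\begin{gather*}
|j(\zeta,c)-j(\zeta,0)|+|j'(\zeta,c)-j'(\zeta,0)|\lesssim|c|^{1/2},\\
|Q_c-Q_0|\lesssim\min(|c|,|\zeta|^{-2}),\qquad\big|Q_c-Q_0-c\,\pa_cQ_c|_{c=0}\big|\lesssim|c|^2|\zeta|^2 .
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
Integrating $\Om'$ from $\Re\zeta$ to $\zeta$, we get $\Im g(\zeta)\ge-\Im\Om(\zeta)\gtrsim s|\zeta|^{-3}$. Also $|g(\zeta)-g(r)|\lesssim sr^{-3}$. Together, these give
\[
|g(\zeta)|\gtrsim(\ell+s)|\zeta|^{-3},\qquad\text{and hence}\qquad|Q_c(\zeta)|\lesssim|\zeta|^{-2}+(\ell+s)^{-2}.
\]
We define $j$ by the Volterra equation
\[
j(\zeta)=1+\int_\zeta^{\zeta+\infty e^{i\vartheta}}\frac{1-e^{-2k(\zeta'-\zeta)}}{2k}\,Q_c(\zeta')j(\zeta')\,d\zeta' .
\]
The kernel and its $\zeta$-derivative are bounded, and $\int_0^\infty|Q_c|\,ds\lesssim r^{-1}+\ell^{-1}$. So the iteration converges. The limit is holomorphic inside $\Sigma$, is continuous in $(\zeta,c)$ where $g\ne0$, and satisfies 1.

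If $|c|\le\eta_1r^{-2}$ with $\eta_1$ small, then $\ell\gtrsim r$ by \eqref{eq:asym}. Thus $|g(\zeta)|\gtrsim|\zeta|^{-2}$ on the whole ray. The bounds on $Q_c-Q_0$ follow by expanding $1/g$ and $1/g^2$ in $c$. They give $\int_0^\infty|Q_c-Q_0|\,ds\lesssim|c|^{1/2}$, and the bound on $j$ follows from the Volterra equation.
\end{proof}

Put $\psi_+=\rho^{-1/2}e^{-kr}j$. For $\Im c>0$, it spans the solutions of finite energy on $[R,\infty)$. We enlarge $R$ so that $|j(R,c)-1|\le\frac12$ for small $c$. By \eqref{eq:vel}, the velocity $V_+$ of $\psi_+$ satisfies
\begin{equation}\label{eq:Vplus}
|V_+|\lesssim|\phi|+|\phi'|+\frac W{|g|}|\phi|,\qquad\phi=e^{-kr}j .
\end{equation}

\subsection{Contribution of the small frequencies}

\begin{proposition}\label{prop:far}
There are $\eta>0$ and $V_0\in\ker\cL$ such that $\cL$ has no eigenvalue in $[-\eta,0)$, and
\[
\lim_{\tau\to+\infty}\|u_\chi(\tau)-\chi(0)V_0\|=0\qquad\text{for every }\chi\in C_c^\infty(-\eta,\eta).
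\]
\end{proposition}

\begin{proof}
{\bf Step 1.} Matching at $r=R$.

Let $c$ be small, with $\Im c\ge0$. By Lemma \ref{lem:ends}, we have $\psi=\psi^*+\alpha_-\psi_-$ on $(0,R]$, where $\psi^*$ and $\psi_-$ are holomorphic in $c$. On $[R,\infty)$, we have $\psi=\alpha_+\psi_+$. Matching $\psi$ and $\psi'$ at $R$ gives
\[
\alpha_\pm=\frac{n_\pm(c)}{D(c)},\qquad D=\rho(\psi_-\psi_+'-\psi_-'\psi_+)\big|_{r=R}.
\]
By Lemma \ref{lem:jost}, $n_\pm$ and $D$ are continuous, and they differ from their values at $0$ by $O(|c|^{1/2})$.

Suppose that $D(0)=0$. Normalize $\psi_-$ so that $\psi_-=\psi_+=:\psi_0$ at $c=0$. Then $\psi_0(R)\ne0$, and $\psi_0$ is a constant multiple of a real function. Green's identity gives
\begin{align*}
\rho(\psi_-'\psi_0-\psi_-\psi_0')(R)&=\int_0^R(\mathcal U_c-\mathcal U_0)\psi_-\psi_0\,dr,\\
\rho(\psi_+'\psi_0-\psi_+\psi_0')(R)&=-\int_R^{R+\infty e^{i\vartheta}}(\mathcal U_c-\mathcal U_0)\psi_+\psi_0\,d\zeta .
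\end{align*}
Multiply the second identity by $\psi_-(R)$ and subtract $\psi_+(R)$ times the first. The left side becomes $\psi_0(R)D(c)$. On the right side, we use $\mathcal U_c-\mathcal U_0=\rho(Q_c-Q_0)$ and Lemma \ref{lem:jost}, and we rotate the ray back to the real axis in the leading term. This gives
\[
D(c)=c\int_0^\infty\Big(\frac{q_0}{\Om^2}+\frac{2N_0}{\Om^3}\Big)\psi_0^2\,\frac{dr}r+O(|c|^{3/2}),
\]
and the integral is not zero.

Whether or not $D(0)=0$, we conclude that $D(c)\ne0$ for small $c\ne0$. This excludes small negative eigenvalues. It also gives
\begin{equation}\label{eq:alpha}
\alpha_\pm(c)=\frac{a}c+O(|c|^{-1/2}).
\end{equation}
Here $a=0$ if $D(0)\ne0$. Otherwise, the constant $a$ is the same for both signs, by the matching of $\psi$ at $R$. Let $V_0\in\ker\cL$ be the velocity of $a\psi_0$, with $V_0=0$ if $a=0$. Put $\widetilde V=V-V_0/c$.

\smallskip
{\bf Step 2.} An integrable bound.

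It follows from \eqref{eq:alpha} and Lemma \ref{lem:jost} that
\begin{equation}\label{eq:near}
\begin{gathered}
\|\widetilde V(c)\|_{L^2((0,R),r\,dr)}\lesssim|c|^{-1/2},\\
|\widetilde V(c,r)|\lesssim|c|^{-1/2}e^{-kr/2}\qquad\text{if }r\ge R,\ |c|\le\eta_1r^{-2}.
\end{gathered}
\end{equation}
Take $\eta$ so small that $r_b\ge2R$ for $0<b\le\eta$. Consider real $b$ with $\eta_1r^{-2}\le|b|\le\eta$. Then $|\alpha_+|+|b|^{-1}\lesssim r^2$.

If $b<0$ or $|r-r_b|\ge1$, then $\ell\gtrsim1$. In that case, $|V_+(b,r)|\lesssim e^{-kr}$ by Lemma \ref{lem:jost} and \eqref{eq:Vplus}.

It remains to consider $0<|\varrho|\le1$, where $\varrho=r-r_b$. Put $\lambda=\Ri(r_b)$. Since $\ka^2N_0=\Ri\cdot(\Om')^2$, \eqref{eq:asym} gives
\[
k^2+Q_b=-\frac\lambda{\varrho^2}+O\Big(\frac1{|\varrho|}\Big),\qquad\frac W{|g|}\lesssim\frac{\Ri(r)}{|\varrho|}\lesssim\frac\lambda{|\varrho|}+1,
\]
uniformly in $b$. At $r=r_b\pm1$, we know that $|\phi|+|\phi'|\lesssim e^{-kr_b}$. Lemma \ref{lem:ode} and \eqref{eq:Vplus} therefore yield
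\[
|V_+(b,r)|\lesssim e^{-kr}\big(\lambda|\varrho|^{\lambda-1}+|\varrho|^{-7/8}\big).
\]
Now fix $r$. As $\lambda=\Ri(r)+O(|\varrho|)$, we have
\[
\lambda|\varrho|^{\lambda-1}\lesssim\big(\Ri(r)+|\varrho|\big)|\varrho|^{\Ri(r)-1}.
\]
The integral of the right side over $|\varrho|\le1$ is bounded, however small $\Ri(r)$ is. Since $|db|\lesssim|d\varrho|$, we have proved that
\begin{equation}\label{eq:L1}
\int_{-\eta}^\eta|\widetilde V(b+i0,r)|\,db\lesssim e^{-kr/2}\qquad(r\ge R).
\end{equation}

\smallskip
{\bf Step 3.} Conclusion.

On each bounded range of $r$, we may let $\ve\to0+$ under the integral of $\widetilde V$ in \eqref{eq:uchi}. This is justified by \eqref{eq:near} near $b=0$, by Proposition \ref{prop:LAP} for $b>0$, and by holomorphy for $b<0$. With \eqref{eq:pole}, we obtain
\[
u_\chi(\tau)=\chi(0)V_0+\frac i{2\pi}\int\chi(b)e^{-ib\tau}\widetilde V(b+i0)\,db+O(\tau^{-\infty}).
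\]
The integral tends to zero in $L^2((0,R),r\,dr)$ by \eqref{eq:near} and the Riemann--Lebesgue lemma. By \eqref{eq:L1}, it tends to zero for each $r\ge R$ and is dominated by $Ce^{-kr/2}$. This completes the proof.
\end{proof}

\section{Linear damping and Kelvin waves}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $c_n\ne0$, define $u_n$ by Lemma \ref{lem:kelvin}. For $c_n=0$, put $u_n=V_0$. By \eqref{eq:GS} and Proposition \ref{prop:far}, the numbers $c_n$ can accumulate only at $1$. Lemma \ref{lem:kelvin} and Propositions \ref{prop:LAP} and \ref{prop:far} show that \eqref{eq:goal} holds for every $\chi\in C_c^\infty(\R\setminus\{1\})$.

Let $\eta$ be as in Proposition \ref{prop:axis}, and let $c_n\in(1,1+\eta)$. Choose $\chi$ supported near $c_n$ with $\chi(c_n)=1$. We now have two asymptotic formulas for $u_\chi$. Multiplying them by $e^{ic_n\tau}$ and averaging in time, we get from the mean ergodic theorem that
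\[
u_n=\mathcal Z\,\mathbf 1_{\{c_n\}}(S)v_0 .
\]
The vectors $\mathbf 1_{\{c_n\}}(S)v_0$ are orthogonal. Hence, for any finite set $\mathcal N$ of such indices and any numbers $|\theta_n|\le1$,
\begin{equation}\label{eq:bessel}
\Big\|\sum_{n\in\mathcal N}\theta_nu_n\Big\|^2\le\|\mathcal Z\|^2\sum_{n\in\mathcal N}\big\|\mathbf 1_{\{c_n\}}(S)v_0\big\|_{\mathfrak G}^2 .
\end{equation}
This proves that the Kelvin series converges unconditionally and uniformly.

Next, fix $\chi\in C_c^\infty(\R)$ equal to $1$ near $[-\|\cL\|-1,\|\cL\|+1]$. For $0<\eta'<\eta$, write $\chi=\chi_1+\chi_2$. Here $0\le\chi_1\le1$ is supported in $I=(1-\eta',1+\eta')$ and equals $1$ near $1$. We apply \eqref{eq:goal} to $\chi_2$, and Proposition \ref{prop:axis} and \eqref{eq:bessel} to $\chi_1$. This gives
\[
\limsup_{\tau\to+\infty}\Big\|u_\chi(\tau)-\sum_ne^{-ic_n\tau}u_n\Big\|\le2\|\mathcal Z\|\,\|\mathbf 1_I(S)v_0\|_{\mathfrak G}.
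\]
Since $\ker(S-1)=0$, the right side tends to zero as $\eta'\to0$.

Finally, $\pa_b\big((1-\chi)U(b+i\ve)\big)$ is bounded in $L^1(\R;X)$, uniformly for $0<\ve\le1$. Integrating by parts in \eqref{eq:laplace} and letting $\ve\to0+$, we get $\|u(\tau)-u_\chi(\tau)\|\lesssim1/\tau$. The theorem follows.
\end{proof}

\section{Decay estimates of the velocity}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
{\bf Step 1.} The leading term.

By a partition of unity, we may assume that $\chi$ is supported in one of the neighbourhoods of Proposition \ref{prop:LAP}. Write $Z_0(b)=Z_0(b,0)$. For $r\in K\setminus[r_1,r_2]$, we have $\chi(\Om(r))=0$ and $V(b+i0,r)$ is smooth in $b$. So $u_\chi=O(\tau^{-\infty})$ there.

For fixed $r\in[r_1,r_2]$, regard $Y$ as a function of $x=b-\Om(r)$. Let $\chi_1$ be a cutoff equal to $1$ near $0$. We write
\[
\chi(b)Y=\chi(\Om(r))\chi_1(x)(x+i0)^{A(r)}Z_0(\Om(r))+\mathcal R(x).
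\]
We have $A_b-A(r)=O(x)$ and $Z_0(b)-Z_0(\Om(r))=O(x)$. Also $|x|^{d(r_b)}\lesssim|x|^{d(r)}$, because $d$ is H\"older continuous. Thus \eqref{eq:Z} and \eqref{eq:power} give, after decreasing $\delta\in(0,\frac12)$,
\[
|\pa_x^j\mathcal R(x)|\lesssim|x|^{d(r)+\delta-j},\qquad j=0,1,2 .
\]
By Lemma \ref{lem:fourier}, the inverse Fourier transforms of $\mathcal R/x$ and $\mathcal R$ are $O(\tau^{-d-\delta})$ and $O(\tau^{-1-d-\delta})$, respectively.

For the main term, we use the classical formula
\[
\frac i{2\pi}\int(x+i0)^se^{-ix\tau}dx=\frac{ie^{i\pi s/2}}{\Gamma(-s)}\,\tau^{-s-1}\qquad(\tau>0).
\]
Both sides are entire in $s$, so we may take $s=A-1$ and $s=A$. The cutoff $\chi_1$ changes the result by $O(\tau^{-\infty})$. In view of \eqref{eq:tang} and $V_r=Y_1/r$, we obtain the two expansions of the theorem with
\[
\xi(r)=e^{i\pi A(r)/2}\,\Gamma\big(1-A(r)\big)^{-1}Z_0(\Om(r)).
\]

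\smallskip
{\bf Step 2.} Optimality.

The matrix in front of $Z_0$ is invertible. So it suffices to show that $u_0\mapsto Z_0(b)$ is onto for each $b\in(0,1)$. Let $Y_+$ and $Y_-$ be nonzero homogeneous solutions on $(0,\infty)\setminus\{r_b\}$ of the form \eqref{eq:trans}, with finite energy near $\infty$ and near $0$, respectively. By Proposition \ref{prop:embed}, their vectors $Z_0^+$ and $Z_0^-$ are linearly independent.

Multiply the components $\psi$, $V_\perp$ and $P$ of the solution $Y_+$ by a smooth function that vanishes for $r\le r_b/4$ and equals $1$ for $r\ge r_b/2$. Define the parallel component by the divergence condition, and call the result $(V^\sharp,P^\sharp)$. At $c=b$, the field
\[
f=gV^\sharp+\frac imMV^\sharp+\nabla P^\sharp
\]
is smooth and supported in $[r_b/4,r_b/2]$. Hence $u_0=\mathbb Pf$ is admissible, and its field $h$ vanishes outside this interval. The field $V^\sharp+h$ solves \eqref{eq:V}, with pressure $P^\sharp$ near $r_b$. By part 3 of Proposition \ref{prop:LAP}, $Z_0(b)=Z_0^+$ for these data. Cutting off $Y_-$ on $[2r_b,3r_b]$ produces $Z_0^-$ in the same way. This completes the proof.
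\end{proof}

\section{Appendix}

\begin{lemma}\label{lem:fourier}
Let $0<s<1$, and let $f$ have compact support. If $|f(x)|\le|x|^{s-1}$ and $|f'(x)|\le|x|^{s-2}$ for $x\ne0$, then $|\check f(\tau)|\le C_s|\tau|^{-s}$. If instead $f$ is continuous and $f'$ satisfies these assumptions, then $|\check f(\tau)|\le C_s|\tau|^{-1-s}$. The constant $C_s$ is locally bounded in $s$.
\end{lemma}

\begin{proof}
The region $|x|\le1/|\tau|$ contributes $O(|\tau|^{-s})$. So does its complement, after one integration by parts. The second statement follows by applying the first to $f'$.
\end{proof}

\begin{lemma}\label{lem:ode}
Let $0<\lambda\le C_0$. Suppose that $|\phi''+\lambda x^{-2}\phi|\le C_0x^{-1}|\phi|$ on $(0,1]$ and that $|\phi(1)|+|\phi'(1)|\le1$. Then
\[
|\phi|\le C,\qquad|\phi'|+\frac\lambda x|\phi|\le C\big(\lambda x^{\lambda-1}+x^{-7/8}\big),
\]
where $C$ depends only on $C_0$.
\end{lemma}

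\begin{proof}
First let $\lambda\le\frac3{16}$. Write $\lambda=\sigma(1-\sigma)$ with $\sigma\le\frac14$, so that $\lambda\le\sigma\le\frac43\lambda$. The function $y=x^{-\sigma}\phi$ satisfies $|(x^{2\sigma}y')'|\le C_0x^{2\sigma-1}|y|$. Hence
\[
|y'(x)|\le Cx^{-1/2}(1+|\log x|)\Big(1+\sup_{[x,1]}|y|\Big).
\]
Gronwall's inequality gives $|y|\le C$ and $|y'|\le Cx^{-3/4}$. This implies the result.

Now let $\lambda\ge\frac3{16}$. The vector $\mathbf y=(\phi,x\phi')$ satisfies $|x\mathbf y'-B\mathbf y|\le C_0x|\mathbf y|$, where $B=\big(\begin{smallmatrix}0&1\\-\lambda&1\end{smallmatrix}\big)$. The eigenvalues of $B$ have real part at least $\frac14$. Thus $|(x/s)^B|\le C(x/s)^{1/8}$ for $x\le s$, and Duhamel's formula gives
\[
x^{-1/8}|\mathbf y(x)|\le C+C\int_x^1s^{-1/8}|\mathbf y(s)|\,ds .
\]
By Gronwall's inequality, $|\mathbf y|\le Cx^{1/8}$, and the result follows.
\end{proof}

\begin{thebibliography}{99}

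\bibitem{AG} N. I. Akhiezer and I. M. Glazman, \emph{Theory of Linear Operators in Hilbert Space}, Vol. II, Appendix I, Dover, 1993.

\bibitem{AO} D. Albritton and W. O\.za\'nski, \emph{Linear and nonlinear instability of vortex columns}, arXiv:2310.20674.

\bibitem{BCV} J. Bedrossian, M. Coti Zelati and V. Vicol, \emph{Vortex axisymmetrization, inviscid damping, and vorticity depletion in the linearized 2D Euler equations}, Ann. PDE 5 (2019).

\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015).

\bibitem{BCJ} R. Beekie, S. Chen and H. Jia, \emph{Optimal linear inviscid damping and vorticity depletion for non-monotonic shear flows}, arXiv:2610.08912.

\bibitem{BoM} F. Bouchet and H. Morita, \emph{Large time behavior and asymptotic stability of the 2D Euler and linearized Euler equations}, Physica D 239 (2010), 948--966.

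\bibitem{BS} S. N. Brown and K. Stewartson, \emph{On the algebraic decay of disturbances in a stratified linear shear flow}, J. Fluid Mech. 100 (1980).

\bibitem{CN} M. Coti Zelati and M. Nualart, \emph{Limiting absorption principles and linear inviscid damping in the Euler--Boussinesq system in the periodic channel}, arXiv:2309.08445.

\bibitem{DJ} J. Dahne and H. Jia, \emph{Dynamics of the linearized two-dimensional Euler equation around the symmetric dipole}, arXiv:2611.35351.

\bibitem{EN} A. Enciso and M. Nualart, \emph{Linear inviscid damping for stably stratified Boussinesq flows}, preprint, 2025.

\bibitem{FSJ} D. Fabre, D. Sipp and L. Jacquin, \emph{Kelvin waves and the singular modes of the Lamb--Oseen vortex}, J. Fluid Mech. 551 (2006).

\bibitem{GS1} Th. Gallay and D. Smets, \emph{Spectral stability of inviscid columnar vortices}, Anal. PDE 13 (2020), 1777--1832.

\bibitem{GS2} Th. Gallay and D. Smets, \emph{On the linear stability of vortex columns in the energy space}, J. Math. Fluid Mech. 21 (2019); arXiv:1811.07584.

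\bibitem{HP} C. J. Heaton and N. Peake, \emph{Algebraic and exponential instability of inviscid swirling flow}, J. Fluid Mech. 565 (2006).

\bibitem{How} L. N. Howard, \emph{Note on a paper of John W. Miles}, J. Fluid Mech. 10 (1961).

\bibitem{HG} L. N. Howard and A. S. Gupta, \emph{On the hydrodynamic and hydromagnetic stability of swirling flows}, J. Fluid Mech. 14 (1962).

\bibitem{Kel} Lord Kelvin, \emph{Vibrations of a columnar vortex}, Phil. Mag. 10 (1880).

\bibitem{LMM} H. Langer, A. Markus and V. Matsaev, \emph{Locally definite operators in indefinite inner product spaces}, Math. Ann. 308 (1997).

\bibitem{MRZ} S. Miao, S. Ren and Z. Zhang, \emph{Asymptotic linear stability of columnar vortices driven by Coriolis force}, arXiv:2603.17268.

\bibitem{Mil} J. W. Miles, \emph{On the stability of heterogeneous shear flows}, J. Fluid Mech. 10 (1961).

\bibitem{RS} A. Roy and G. Subramanian, \emph{Linearized oscillations of a vortex column: the singular eigenfunctions}, J. Fluid Mech. 741 (2014).

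\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping and vorticity depletion for shear flows}, Ann. PDE 5 (2019).

\bibitem{YL} J. Yang and Z. Lin, \emph{Linear inviscid damping for Couette flow in stratified fluid}, J. Math. Fluid Mech. 20 (2018).

\end{thebibliography}

\end{document}
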